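# Volume-maximizing spacelike graphs with rough boundary data: uniqueness, regularity and stability in every codimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Warren proved that gradient graphs of convex solutions of $\det D^2u=c$ maximize volume in split signature. We solve the volume maximization problem for graphs in $\mathbb R^{n,m}$, over any bounded open set and for any continuous boundary values that admit a weakly spacelike extension. The maximizer is unique. It is real analytic and spacelike exactly outside the set where all competitors coincide, and we describe that set explicitly. For $n\ge3$, a competitor at timelike distance $\tau$ from the maximizer loses volume at least $c_n\tau^n$, where $c_n$ depends only on $n$. The exponent is sharp. For $n=2$ there is a sharp logarithmic correction.

## 1. Introduction

### 1.1. The problem

Let $n\ge2$ and $m\ge1$. Let $\mathbb R^{n,m}$ be $\mathbb R^n\times\mathbb R^m$ with the quadratic form $q(x,y)=|x|^2-|y|^2$ and the associated bilinear form $\langle\cdot,\cdot\rangle$. For $\mathbb R^m$-valued maps $f,g$ we write $F(x)=(x,f(x))$ and $G(x)=(x,g(x))$.

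A map on an open set $\Omega\subset\mathbb R^n$ is *weakly spacelike* if it is 1-Lipschitz on every segment contained in $\Omega$. For bounded $\Omega$ and $\varphi\in C(\partial\Omega;\mathbb R^m)$, put
$$\mathcal C(\Omega,\varphi)=\{g\in C(\overline\Omega;\mathbb R^m): g \text{ is weakly spacelike in }\Omega,\ g|_{\partial\Omega}=\varphi\},$$
$$\operatorname{Vol}(g)=\int_\Omega J(Dg)\,dx,\qquad J(P)=\sqrt{\det(I-P^TP)}.$$

A point is *regular* for $f$ if, near that point, $f$ is $C^2$, $\|Df\|<1$, and $f$ solves the maximal surface system
$$\sum_{i,j}\gamma^{ij}\partial_i\partial_jf=0,\qquad (\gamma_{ij})=I-Df^TDf. \tag{1.1}$$
By elliptic regularity, $f$ is real analytic near such a point.

A *light segment* of $f$ is a nondegenerate segment on which $f$ preserves distances, and is therefore affine. No point of a closed light segment is regular.

### 1.2. Previous results

Warren [W, Theorem 1.1] considers a convex solution of $\det D^2u=c$ on a bounded simply connected domain with connected $C^1$ boundary. He proves that its gradient graph uniquely maximizes volume among homologous $C^1$ spacelike surfaces with the same boundary. As Harvey and Lawson point out, the calibration goes back to Mealy [HL]. The calibration inequality has been extended to currents and to optimal transport [HL, KMW].

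Without a calibration, the strongest results I know are the following.

* **Codimension one.** For $m=1$, Bartnik and Simon [BS] treat arbitrary bounded domains and weakly spacelike data. The maximizer is unique, and it is smooth and spacelike outside the light segments joining boundary points. Their anti-peeling theorem says that every light segment extends to the boundary.
* **Any codimension, smooth acausal data.** Improving a small-data result of Thorpe [Th], Yang Li [L, Theorem 1.1] proved the following. *If $\Omega$ is a smooth bounded domain, $\varphi$ is smooth, and $|\varphi(a)-\varphi(b)|<|a-b|$ for all $a\ne b$ in $\partial\Omega$, then (1.1) has a unique spacelike solution in $C^\infty(\overline\Omega)$ with boundary values $\varphi$.* He also shows that it maximizes volume among smooth spacelike graphs.

Troubat [Tr, §5.2] obtains existence of weak maximizers in higher signature by compactness. The related asymptotic Plateau problem in pseudo-hyperbolic space is solved in [LTW, SST].

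### 1.3. New results

We remove all of Li's hypotheses on the domain and the data, and we make the volume inequality quantitative. Assume only that $\mathcal C=\mathcal C(\Omega,\varphi)$ is nonempty. Define the *forced set*
$$Z=\{x\in\Omega:\ \text{all members of }\mathcal C\text{ take the same value at }x\}.$$

Fix $g\in\mathcal C$ and put $Z_0=\partial\Omega$. Let $Z_{k+1}$ be the union of $Z_k$ and all open segments $(a,b)\subset\Omega$ with $a,b\in Z_k$ and $|g(a)-g(b)|=|a-b|$. By induction, all members of $\mathcal C$ agree on $Z_k$. Hence $Z_k$ does not depend on $g$, and $\Omega\cap Z_k\subset Z$.

Call a weakly spacelike map *weakly maximal* if every point of its domain is either regular or an interior point of a light segment.

**Theorem 1.** *Let $\Omega\subset\mathbb R^n$ be any bounded open set, and suppose $\mathcal C(\Omega,\varphi)\neq\emptyset$.*

1. *$\operatorname{Vol}$ has exactly one maximizer $f$ in $\mathcal C(\Omega,\varphi)$.*
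2. *The set of regular points of $f$ is exactly $\Omega\setminus Z$.*
3. *$Z=\Omega\cap Z_{\min(n,m)}$. If $\varphi$ is 1-Lipschitz, then $Z$ is the union of the sets $\Omega\cap\operatorname{conv}S$, over all $S\subset\partial\Omega$ on which $\varphi$ preserves distances.*
4. *$f$ is the only weakly maximal member of $\mathcal C(\Omega,\varphi)$.*

This gives a necessary and sufficient condition for classical solvability. The system (1.1) has a spacelike solution in $C^2(\Omega)\cap C(\overline\Omega)$ with boundary values $\varphi$ if and only if $\mathcal C\ne\emptyset$ and $Z_1=\partial\Omega$. The solution is then unique.

For $f,g\in\mathcal C$, define the *timelike distance* $\tau(f,g)\ge0$ by
$$\tau(f,g)^2=\sup\{|f(x)-g(y)|^2-|x-y|^2:\ [x,y]\subset\Omega\}.$$
Taking $x=y$ shows that $\tau(f,g)\ge\|f-g\|_\infty$. Put $\Psi(0)=0$ and
$$\Psi(t)=t^n\quad(n\ge3),\qquad \Psi(t)=\frac{t^2}{\log(2+\operatorname{diam}\Omega/t)}\quad(n=2).$$

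**Theorem 2.** *There is $c_n>0$, depending only on $n$, such that the maximizer $f$ of Theorem 1 satisfies*
$$\operatorname{Vol}(f)-\operatorname{Vol}(g)\ \ge\ c_n\Psi(\tau(f,g))\qquad\text{for all }g\in\mathcal C(\Omega,\varphi).$$
*In particular, $\operatorname{Vol}(f)-\operatorname{Vol}(g)\ge c_n\|f-g\|_\infty^n$ for $n\ge3$. The function $\Psi$ is optimal up to a constant factor as $t\to0$.*

The constant does not depend on the domain, the codimension, or how close $f$ is to being null.

**Corollary 3.**

1. *Locally uniform limits of weakly maximal maps are weakly maximal.*
2. *A map $f:\mathbb R^n\to\mathbb R^m$ is weakly maximal if and only if either it is affine with $\|Df\|<1$, or*
$$f(te+x')=tv+\tilde f(x')\qquad(t\in\mathbb R,\ x'\perp e)$$
*for unit vectors $e,v$ and a 1-Lipschitz map $\tilde f:e^\perp\to v^\perp$.*

To my knowledge, for $m\ge2$ the uniqueness, regularity and structure statements of Theorem 1 are new beyond the smooth acausal case. Theorem 2 is new for $m\geq 2$ even in the settings of Warren and Li. Section 6 derives a strengthened form of Warren's theorem and covers singular Alexandrov solutions. Corollary 3(2) extends the Bernstein theorem of Jost and Xin [JX] to all locally maximizing entire graphs.

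The codimension-one arguments do not carry over. The scalar comparison principle is unavailable, $J$ is not concave when $\min(n,m)\ge3$, and anti-peeling is false (Section 7).

### 1.4. Tools and credit

From [L] we use the existence statement above, and only for balls and data with Lipschitz constant less than one. Writing a competitor as a normal graph and applying the arithmetic–geometric mean inequality is also Li's idea. We combine it with a contact set, as in the Alexandrov–Bakelman–Pucci method.

Lemma 2.2 is a version of the gradient estimate of Cheng–Yau [CY] and Jost–Xin [JX], with a Pogorelov-type cutoff. It matters here that its centre need not lie on the submanifold. Proposition 3.2 is modelled on Caffarelli's localization theorem [C].

Throughout, $c,C,C_0,C_1,\dots$ denote positive constants depending only on $n$, except that $c$ in $\det D^2u=c$ is arbitrary.

## 2. Estimates on maximal graphs

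In this section $U\subset\mathbb R^n$ is bounded and open, and every point of $U$ is regular for $f$. We identify $U$ with the graph and use the induced metric $\gamma$. Its measure is $\mu$, its distance is $d$, and its balls are $B(x,r)$. The normal spaces are negative definite, and for a normal vector we write $|\nu|^2=-q(\nu)$.

Let $A$ be the second fundamental form, which is trace-free. Define $A_\nu$ by $\langle A_\nu e,e'\rangle=\langle A(e,e'),\nu\rangle$. The Gauss equation and Simons' identity (see [I] and [JX, §2]) read
$$\operatorname{Ric}(e,e)=\sum_j|A(e,e_j)|^2\ge0, \tag{2.1}$$
$$\tfrac12\Delta|A|^2=|\nabla A|^2+\sum_{\alpha,\beta}|[A_\alpha,A_\beta]|^2+\sum_{\alpha,\beta}(\operatorname{tr}A_\alpha A_\beta)^2\ \ge\ n^{-2}|A|^4. \tag{2.2}$$
Here $\alpha,\beta$ index an orthonormal normal frame. The last inequality holds because the Gram matrix $(\operatorname{tr}A_\alpha A_\beta)$ has trace $|A|^2$ and rank at most $n^2$.

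Let $\delta(x)$ be the infimum of the lengths of curves in $U$ that start at $x$ and lie in no compact subset of $U$. Since $\gamma\le I$, we have $0<\delta\le\operatorname{diam}U$. The function $\delta$ is 1-Lipschitz for $d$.

By the local Hopf–Rinow theorem, closed balls about $x$ of radius $s<\delta(x)$ are compact, and their points are joined to $x$ by minimizing geodesics. Intersecting almost minimizing curves with the sphere of radius $s$, and passing to a limit, gives a point $x'$ with
$$d(x,x')=s,\qquad \delta(x')=\delta(x)-s. \tag{2.3}$$

**Lemma 2.1.** *There is $C_0\ge1$ such that the following hold for every $x\in U$, with $r=r(x)=\delta(x)/(4C_0)$.*

*(a) $|A|(x)\le C_0/\delta(x)$. Consequently $|A|\le1/(2r)$ on $B(x,r)$.*

*(b) At $x$ we have $(\gamma^{ij})\le(2\operatorname{diam}U/r)^2I$ and $|\partial_i\partial_jf|\le|A|$.*

*(c) There is a diffeomorphism $\sigma$ from the Euclidean ball $\{|\xi|<r\}$ onto an open set $V(x)$, with*
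$$\sigma(0)=x,\qquad \tfrac12|e|\le|d\sigma(e)|\le|e|,\qquad B(x,r/2)\subset V(x)\subset B(x,r).$$
*In particular, $\mu(B(x,s))\ge cs^n$ for $s\le r$.*

*Proof.* (a) This is the standard argument of [CY, JX]. Let $u=|A|^2$, $R<\delta(x)$ and $\zeta=R^2-d(x,\cdot)^2$. Laplacian comparison gives $\Delta\zeta\ge-2n$, and $|\nabla\zeta|\le2R$ on $B(x,R)$. As usual, Calabi's barrier handles the cut locus. At a positive maximum of $\zeta^2u$ on $\overline{B(x,R)}$ we have $\nabla u/u=-2\nabla\zeta/\zeta$, so (2.2) gives
$$0\ge\Delta\log(\zeta^2u)\ge\frac{2u}{n^2}-\frac{6|\nabla\zeta|^2}{\zeta^2}-\frac{4n}{\zeta}.$$
Thus $\zeta^2u\le n^2(12+2n)R^2$. Evaluate at $x$ and let $R\to\delta(x)$.

(b) For $a\in\mathbb R^{n,m}$ put $\ell_a=\langle F,a\rangle$. Then
$$\nabla^2\ell_a=\langle A,a^\perp\rangle,\qquad |a^\perp|^2=|\nabla\ell_a|^2-q(a). \tag{2.4}$$
Take $a=(e,0)$ with $e$ a Euclidean unit vector. Then $|\nabla\ell_a|\ge1$, and $|\nabla\log|\nabla\ell_a||\le1/(2r)$ on $B(x,r)$. Hence $|\nabla\ell_a|\ge\frac12|\nabla\ell_a|(x)$ on that ball. Following the unit speed gradient line from $x$ for length $r$ gives
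$$\tfrac r2|\nabla\ell_a|(x)\le\operatorname{osc}_U\ell_a\le\operatorname{diam}U.$$
Since $|\nabla\ell_a|^2=\sum\gamma^{ij}e_ie_j$, this is the first bound. For the second, note that $A(\partial_i,\partial_j)=(0,\partial_i\partial_jf)^\perp$, that $|(0,\eta)^\perp|\ge|\eta|$ by (2.4), and that $|\partial_i|\le1$.

(c) Let $a$ be a unit normal at $x$. Then $\nabla\ell_a(x)=0$, and (2.4) gives $|\nabla\ell_a|\le\sinh\frac12<1$ on $B(x,r)$. Let $\pi$ be the orthogonal projection of $F-F(x)$ onto the tangent plane at $x$. For a vector $e$ tangent at a point of $B(x,r)$,
$$|d\pi(e)|^2=|e|^2+\sup_a\langle e,a\rangle^2,$$
where $a$ ranges over the unit normals at $x$. Therefore $|e|\le|d\pi(e)|\le2|e|$.

So $\pi$ is a local diffeomorphism that does not decrease length. Radial segments of length less than $r$ therefore lift through $\pi$ from $x$, and the lifts define a smooth inverse branch $\sigma$. A curve from $x$ of length less than $r/2$ projects into $\{|\xi|<r\}$. By uniqueness of lifts, it lies in the image of $\sigma$. ∎

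**Lemma 2.2.** *Let $p\in\mathbb R^{n,m}$, $\kappa\ge0$, and $w=\kappa-q(F-p)$. Let $O\subset U$ be a nonempty open set on which $w>0$, and suppose $O\cap\{w\ge t\}$ is compact for every $t>0$. Put $W=\max_Ow$. Then*
$$\delta(x)\ge c\sqrt W\,\big(w(x)/W\big)^{8n+1}\qquad(x\in O).$$

*Proof.* Put $X=F-p$, $\psi=q(X)/2$ and $v=|\nabla\psi|=|\nabla w|/2$. Then $\nabla\psi$ is the tangential part of $X$, and
$$\nabla^2\psi=I+T,\qquad T=A_{X^\perp},\qquad\Delta\psi=n,\qquad |X^\perp|^2=v^2+w-\kappa\le v^2+W\ \text{ on }O.$$
Where $v>0$, let $e_1=\nabla\psi/v$. We have $\nabla v=e_1+Te_1$. Since $T$ is symmetric and trace-free, $|T|^2\ge(1+\frac1n)|Te_1|^2$. By (2.1) and Cauchy–Schwarz, $|Te_1|^2\le(v^2+W)\operatorname{Ric}(e_1,e_1)$. Bochner's formula now gives
$$v^2\Delta\log v=\tfrac12\Delta v^2-2|\nabla v|^2\ge\Big(1+\frac1n+\frac{v^2}{v^2+W}\Big)|Te_1|^2-2|\nabla v|^2. \tag{2.5}$$

Let $\beta=8n$, $0<\varepsilon<W$ and $\eta=w-\varepsilon$. Consider a positive maximum of $\eta^\beta v$ on the compact set $O\cap\{\eta\ge0\}$. We claim that $v^2<2nW$ there.

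Suppose instead that $v^2\ge2nW$. The first derivative condition gives
$$s:=|\nabla v|=2\beta v^2/\eta\ge32n^2.$$
Also $|Te_1|\ge s-1$. So (2.5) yields
$$v^2\Delta\log v\ge\Big(2+\frac1{2n}\Big)(s-1)^2-2s^2\ge\frac{s^2}{2n}-5s\ge\frac{s^2}{4n}.$$
That is, $\Delta\log v\ge8\beta v^2/\eta^2$. Since $\Delta\eta=-2n$ and $|\nabla\eta|=2v$,
$$\Delta\log(\eta^\beta v)\ge\frac{8\beta v^2}{\eta^2}-\frac{2n\beta}{\eta}-\frac{4\beta v^2}{\eta^2}=\frac{\beta(4v^2-2n\eta)}{\eta^2}>0.$$
This is impossible at a maximum, and the claim follows.

Letting $\varepsilon\to0$, we obtain $w^\beta v\le\sqrt{2n}\,W^{\beta+1/2}$, and hence $|\nabla w^{\beta+1}|\le CW^{\beta+1/2}$ on $O$. A curve from $x$ that lies in no compact subset of $U$ reaches each level $w=t\in(0,w(x))$ before it leaves $O$. Its length is therefore at least $c\,w(x)^{\beta+1}W^{-\beta-1/2}$. ∎

## 3. Light segments and limits of maximal graphs

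For a convex combination $p=\sum t_iP_i$ in $\mathbb R^{n,m}$ and any $X$, we have
$$\sum_it_i\,q(X-P_i)=q(X-p)+\tfrac12\sum_{i,j}t_it_j\,q(P_i-P_j). \tag{3.1}$$
Call a set $S$ *null* for $f$ if $f$ preserves distances on $S$. Equivalently, $q(F(a)-F(b))=0$ for all $a,b\in S$.

**Lemma 3.1.** *Let $f$ be 1-Lipschitz on a set $K\subset\mathbb R^n$.*

*(a) If $S\subset K$ is null and $x=\sum t_ib_i\in K$ is a convex combination of points of $S$, then $f(x)=\sum t_if(b_i)$.*

*(b) Let $\{a_i\}$ and $\{b_j\}$ be finite null subsets of $K$. Let $a=\sum s_ia_i$ and $b=\sum t_jb_j$ be convex combinations that lie in $K$ and have positive weights. Then $\{a,b\}$ is null if and only if $\{a_i\}\cup\{b_j\}$ is null. In particular, $K\cap\operatorname{conv}S$ is null whenever $S\subset K$ is.*

*Proof.* For (a), apply (3.1) with $X=F(x)$ and $P_i=F(b_i)$. The left side is nonnegative, and the right side equals $-|f(x)-\sum t_if(b_i)|^2$. For (b), part (a) and two applications of (3.1) give
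$$q(F(a)-F(b))=\sum_{i,j} s_it_j\,q(F(a_i)-F(b_j)).$$
Every term on the right is nonnegative. ∎

The next result replaces the anti-peeling theorem.

**Proposition 3.2.** *Let $f_j$ be regular at every point of an open set, and let $f_j\to f$ locally uniformly. Then $f$ is weakly maximal.*

*Proof.* Clearly $f$ is weakly spacelike. Fix a point $x$ and a Euclidean ball $D$ centred at $x$ whose closure lies in the domain. Then $f$ is 1-Lipschitz on $\overline D$. Consider the compact, possibly empty, set
$$S=\{b\in\partial D: q(F(b)-F(x))=0\}.$$

*Case 1: $F(x)\in\operatorname{conv}F(S)$.* Write $F(x)=\sum t_iF(b_i)$ with $b_i\in S$ and $t_i>0$. By (3.1) with $X=F(x)$, the set $\{b_i\}$ is null. By Lemma 3.1, so is its convex hull. The point $x$ lies in the relative interior of this hull, which is not a single point because $x\notin\partial D$. Thus $x$ is interior to a light segment.

*Case 2: $F(x)\notin\operatorname{conv}F(S)$.* By separation, there is an affine function $\ell(X)=1+2\langle a,X-F(x)\rangle$ that is negative on $F(S)$. The function $q(X-F(x))$ is nonnegative on $F(\partial D)$, and it is positive on the compact set $F(\partial D)\cap\{\ell\ge0\}$. So, for large $\lambda$,
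$$w(X)=\lambda^{-1}\ell(X)-q(X-F(x))$$
is negative on $F(\partial D)$, while $w(F(x))=1/\lambda$. Completing the square gives
$$w(X)=\kappa-q(X-p),\qquad p=F(x)+a/\lambda,\qquad\kappa=\lambda^{-1}+\lambda^{-2}q(a).$$
Fix $\lambda$ so large that also $\kappa>0$.

For large $j$, the functions $w\circ F_j$ are negative on $\partial D$, uniformly bounded on $D$, and at least $1/(2\lambda)$ on a fixed ball $D'\ni x$. Apply Lemma 2.2 to $f_j$, with $U=D$ and $O=D\cap\{w\circ F_j>0\}$. It bounds $\delta_j$ from below on $D'$, uniformly in $j$.

By Lemma 2.1(a) and (b), the metrics $I-Df_j^TDf_j$ are uniformly positive on $D'$, and $D^2f_j$ is uniformly bounded there. Schauder estimates for (1.1) give $f_j\to f$ in $C^2_{\rm loc}(D')$. So $x$ is regular. ∎

**Proposition 3.3.** *If $f\in\mathcal C(\Omega,\varphi)$ is weakly maximal, then its set of nonregular points equals both $Z$ and $\Omega\cap Z_{\min(n,m)}$.*

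*Proof.* For $x\in\Omega$ let
$$L_x=\{e\in\mathbb R^n:\ [x-\varepsilon e,x+\varepsilon e]\text{ is null for some }\varepsilon>0\}.$$
By hypothesis, $x$ is nonregular if and only if $L_x\ne\{0\}$. We will apply Lemma 3.1 on balls contained in $\Omega$, where $f$ is 1-Lipschitz.

*$L_x$ is a linear subspace of dimension at most $\min(n,m)$.* Let $e_1,\dots,e_k\in L_x$. By Lemma 3.1(b) with $a=b=x$, the points $x\pm\varepsilon e_i$ together form a null set for small $\varepsilon$. So $f$ is an affine isometry on their convex hull. Hence their span lies in $L_x$ and has dimension at most $m$.

*If $[y,y']\subset\Omega$ is a light segment and $z\in(y,y')$, then $L_y\subset L_z$.* Let $\rho$ be the Euclidean distance from $[y,y']$ to $\partial\Omega$. First suppose $|z-y|<\rho$, and choose $z'\in(z,y')$ with $|z'-y|<\rho$. If $e\in L_y$, Lemma 3.1(b) shows that $\operatorname{conv}\{y-\varepsilon e,y+\varepsilon e,z'\}$ is null for small $\varepsilon$. This set contains a segment in direction $e$ centred at $z$, so $e\in L_z$. The general case follows in finitely many steps of length less than $\rho$.

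*If $1\le\dim L_x\le k$, then $x\in Z_k$.* We use induction on $k$, the case $k=0$ being vacuous. Take $0\ne e\in L_x$. Let $(a,b)$ be the maximal open light segment in $\Omega$ through $x$ with direction $e$.

Suppose $b\in\Omega$. Then $b$ is not regular, so $L_b\ne\{0\}$. We have shown that $L_b\subset L_x$. Moreover $e\notin L_b$, since otherwise the light segment would extend past $b$. Thus
$$\{0\}\ne L_b\subsetneq L_x, \tag{3.2}$$
and $b\in Z_{k-1}$ by induction. If instead $b\in\partial\Omega$, then $b\in Z_0\subset Z_{k-1}$. The same applies to $a$, so $x\in Z_k$.

Hence every nonregular point lies in $\Omega\cap Z_{\min(n,m)}\subset Z$. Conversely, near a regular point we can add a small bump function to $f$ without leaving $\mathcal C$. So no regular point lies in $Z$. ∎

## 4. The quantitative comparison

**Proposition 4.1.** *Let $f,g\in\mathcal C(\Omega,\varphi)$, and suppose every point of $U=\{x\in\Omega:f(x)\ne g(x)\}$ is regular for $f$. Then*
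$$\mathcal D:=\operatorname{Vol}(f)-\operatorname{Vol}(g)\ge c_n\Psi(\tau(f,g)).$$

*Proof.* Write $\tau=\tau(f,g)$. Whenever $b\in[x,y]\subset\Omega$, we have
$$|f(x)-g(y)|\le|x-y|+|f(b)-g(b)|. \tag{4.1}$$
If $U$ is empty, then $\tau=0$ and there is nothing to prove. So assume $U\ne\emptyset$. Since $Df=Dg$ almost everywhere outside $U$, only $U$ contributes to $\mathcal D$. We use the notation of Section 2 for $f|_U$. Put
$$\omega(x,y)=-q(F(x)-G(y)),\qquad\mathcal W=\{(x,y):[x,y]\subset\Omega,\ \omega(x,y)>0\}.$$

The set $\mathcal W$ is open and contains the diagonal of $U$. Let $\Lambda$ be an upper bound for $|f(x)-g(y)|+|x-y|$. If $(x,y)\in\mathcal W$ and $\omega(x,y)\ge t>0$, then (4.1) puts the whole segment $[x,y]$ in the compact set $\{|f-g|\ge t/\Lambda\}\subset U$. Consequently $\mathcal W\subset U\times U$, and
$$\mathcal W\cap\{\omega\ge t\}\text{ is compact for every }t>0. \tag{4.2}$$

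**Step 1: the normal field.** We claim that for each $x\in U$ there is exactly one $y=Y(x)$ such that $(x,y)\in\mathcal W$ and $G(y)-F(x)$ is normal to the graph of $f$ at $x$.

Let $P=Df(x)$, so that $\|P\|<1$, and let $O_x=\{y:(x,y)\in\mathcal W\}$. We seek the zeros in $O_x$ of $\Phi_1$, where
$$\Phi_s(y)=y-x-sP^T(g(y)-f(x)),\qquad0\le s\le1.$$
For $y\in\partial O_x$ we have $y\ne x$, and $\omega(x,y)=0$ by (4.2). Thus $|g(y)-f(x)|=|y-x|$, and $\Phi_s(y)\ne0$. Since $x\in O_x$, it follows that $\deg(\Phi_1,O_x,0)=\deg(\Phi_0,O_x,0)=1$.

Near a zero $y_0$ we have $|\Phi_1(y)-(y-y_0)|\le\|P\|\,|y-y_0|$. So every zero is isolated and has index $+1$. This proves the claim.

Near $(x,Y(x))$, the equation $y=x+Df(x)^T(g(y)-f(x))$ is a fixed point equation for a uniform contraction in $y$, with Lipschitz dependence on $x$. Since $\mathcal W$ is open, its local solution is $Y$. Hence $Y$ is locally Lipschitz, and so are
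$$\nu=G\circ Y-F,\qquad h=|\nu|=\sqrt{\omega(\cdot,Y(\cdot))}>0.$$

Let $M=I-A_\nu$, so that $\operatorname{tr}M=n$. Almost everywhere, $d(G\circ Y)(e)=Me+\nabla_e^\perp\nu$. Since $g$ is weakly spacelike, the pulled-back form $Q(e)=q(d(G\circ Y)(e))$ satisfies
$$0\le Q(e)=|Me|^2-|\nabla^\perp_e\nu|^2\le|Me|^2-dh(e)^2. \tag{4.3}$$
In particular,
$$|\nabla h|\le\|M\|\le1+h|A|\qquad\text{a.e. in }U. \tag{4.4}$$

**Step 2: the contact set.** For $y\in U$ let $O^y=\{x:(x,y)\in\mathcal W\}$. Define
$$E=\{x\in U:\ x\text{ maximizes }\omega(\cdot,Y(x))\text{ on }O^{Y(x)}\}.$$
This set is relatively closed in $U$, because $\mathcal W$ is open and $Y$ is continuous.

For every $y\in U$, the function $\omega(\cdot,y)$ attains a maximum on $O^y$, by (4.2). At a maximum point $x$, the vector $G(y)-F(x)$ is normal. So $y=Y(x)$ and $x\in E$. Hence
$$Y(E)=U.$$
In the same way, a maximum of $\omega$ on $\mathcal W$ gives a point $x_0\in E$ with $h(x_0)=\tau$.

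For $x\in E$, apply Lemma 2.2 with $\kappa=0$, $p=G(Y(x))$ and $O=O^{Y(x)}$. Here $w(x)=W=h(x)^2$, so
$$h\le C_1\delta\qquad\text{on }E. \tag{4.5}$$

At $x\in E$, the Hessian of $\frac12q(F-p)$ is $M$, so $M\ge0$. Since $\operatorname{tr}M=n$, we get $\det M\le1$ and $\|M\|\le n$. By (4.4), $|\nabla h|\le n$ almost everywhere on $E$. If $M$ is invertible, (4.3) gives
$$\det Q\le(\det M)^2\big(1-|M^{-1}\nabla h|^2\big)\le1-|\nabla h|^2/n^2,$$
with determinants taken relative to $\gamma$. If $M$ is singular, then $\det Q=0$ and the final bound still holds.

The area formula shows that, for almost every $x$, either $\det DY(x)=0$ or $g$ is differentiable at $Y(x)$. Using $Y(E)=U$, the area formula and the chain rule, we obtain
$$\int_UJ(Dg)\,dy\le\int_EJ(Dg(Y(x)))\,|\det DY|\,dx\le\int_E\sqrt{\det Q}\,d\mu\le\int_E\Big(1-\frac{|\nabla h|^2}{2n^2}\Big)d\mu.$$
Therefore
$$\mathcal D\ge\mu(U\setminus E)+\frac1{2n^2}\int_E|\nabla h|^2d\mu. \tag{4.6}$$

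**Step 3: a chain of charts.** Let $\theta=1/(16C_0)$. Starting from $x_0$, use (2.3) to choose points $x_k$ with
$$\delta_k:=\delta(x_k)=(1-\theta)^k\delta_0,\qquad d(x_k,x_{k+1})=\theta\delta_k.$$
Let $r_k=r(x_k)$, $V_k=V(x_k)$ and $\sigma_k$ be given by Lemma 2.1.

Since $d(x_k,x_{k+1})=r_k/4$, both $V_k$ and $V_{k+1}$ contain $B(x_{k+1},r_k/4)$. So
$$\mu(V_k\cap V_{k+1})\ge c\delta_k^n. \tag{4.7}$$
On $V_k$ we have $\frac34\delta_k\le\delta\le\frac54\delta_k$. Hence each point lies in at most $C$ of the sets $V_k$.

Put $\rho=\varepsilon\tau$, where $\varepsilon=\varepsilon(n)\le1/C_1$ will be fixed below. Until then, no constant depends on $\varepsilon$. By (4.5), $\delta_0\ge\rho$. Let $N$ be the last index with $\delta_N\ge\rho$, so that $\delta_N\le2\rho$.

If some $V_k$ with $k\le N$ misses $E$, then (4.6) gives $\mathcal D\ge\mu(V_k)\ge c\varepsilon^n\tau^n$. This implies the proposition. So assume that each of $V_0,\dots,V_N$ meets $E$.

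By (4.4) and Lemma 2.1(a), $|\nabla\log(h+2r_k)|\le1/(2r_k)$ on $V_k$. So $\log(h+2r_k)$ oscillates by at most $1$ on $V_k$. Using (4.5) at one point of $V_k\cap E$, and then (4.4) again, we find
$$h\le C\delta_k,\qquad|\nabla h|\le C\qquad\text{on }V_k\quad(k\le N). \tag{4.8}$$
Put $\mathcal E_k=\int_{V_k}|\nabla h|^2d\mu$. By (4.8),
$$\mathcal E_k\le\int_{V_k\cap E}|\nabla h|^2d\mu+C\mu(V_k\setminus E).$$
Bounded overlap and (4.6) now give
$$\sum_{k\le N}\mathcal E_k\le C\mathcal D. \tag{4.9}$$

**Step 4: summation.** Let $a_k$ be the Euclidean mean of $h\circ\sigma_k$, and put
$$\mathcal I=\int_\rho^{2\delta_0}s^{1-n}\,ds.$$
By (4.8), $a_N\le C\rho$.

The Poincaré inequality on a Euclidean ball gives $\int_{V_k}|h-a_k|^2d\mu\le C\delta_k^2\mathcal E_k$. With (4.7), this yields
$$|a_k-a_{k+1}|\le C\delta_k^{1-n/2}(\mathcal E_k+\mathcal E_{k+1})^{1/2}.$$
The $\delta_k$ form a geometric sequence, so $\sum_{k\le N}\delta_k^{2-n}\le C\mathcal I$. By Cauchy–Schwarz and (4.9),
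$$|a_0-a_N|\le C(\mathcal D\mathcal I)^{1/2}.$$

Finally, the potential estimate [GT, Lemma 7.16] on the first chart gives
$$|h(x_0)-a_0|\le C\int_{|\xi|<r_0}|D(h\circ\sigma_0)|\,|\xi|^{1-n}d\xi\le C\rho+C(\mathcal E_0\mathcal I)^{1/2}.$$
Here we used (4.8) where $|\xi|<\rho$, and Cauchy–Schwarz elsewhere.

Adding the three estimates, we get
$$\tau\le C_2\varepsilon\tau+C_2(\mathcal D\mathcal I)^{1/2}.$$
Fix $\varepsilon=\min\{1/C_1,1/(2C_2)\}$. Then $\mathcal D\ge c\tau^2/\mathcal I$. If $n\ge3$, then $\mathcal I\le(\varepsilon\tau)^{2-n}$. If $n=2$, then $\mathcal I=\log(2\delta_0/(\varepsilon\tau))\le C\log(2+\operatorname{diam}\Omega/\tau)$. In both cases $\mathcal D\ge c_n\Psi(\tau)$. ∎

## 5. Proofs of the main results

Propositions 3.3 and 4.1 together give:

> **(∗)** A weakly maximal $f\in\mathcal C(\Omega,\varphi)$ satisfies the inequality of Theorem 2. In particular, it is the unique maximizer.

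Indeed, any $g\in\mathcal C$ agrees with $f$ on $Z$, and $f$ is regular outside $Z$. It remains to produce a weakly maximal member of $\mathcal C$.

**Lemma 5.1.** *If $\mathcal C\ne\emptyset$, then $\operatorname{Vol}$ attains its maximum on $\mathcal C$.*

*Proof.* Let $g\in\mathcal C$ and $x,y\in\overline\Omega$. If $[x,y]$ misses $\partial\Omega$, then $|g(x)-g(y)|\le|x-y|$. Otherwise, let $b$ and $b'$ be the first and last points of $[x,y]$ on $\partial\Omega$. Then
$$|g(x)-g(y)|\le|x-b|+|\varphi(b)-\varphi(b')|+|b'-y|. \tag{5.1}$$
So $\mathcal C$ is bounded and equicontinuous. It is also closed, and hence compact, in $C(\overline\Omega)$.

We show that $\operatorname{Vol}$ is upper semicontinuous. Let $P,R$ be $m\times n$ matrices with $\|P\|\le1$ and $\|R\|<1$. Orthogonal projection onto the graph of $R$ does not decrease $q$. Applied to the graph of $P$, this says
$$(I-R^TP)^T(I-R^TR)^{-1}(I-R^TP)\ge I-P^TP.$$
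Since $\det(I-R^TP)>0$, taking determinants gives $J(P)\le\det(I-R^TP)/J(R)$.

Let $g_j\to g$ in $\mathcal C$, and take $R=sDg(x)$ with $0<s<1$. The upper bound is an affine function of the minors of $P$, with bounded measurable coefficients. The minors of $Dg_j$ converge weak-$*$ in $L^\infty$ to those of $Dg$. Hence
$$\limsup_j\operatorname{Vol}(g_j)\le\int_\Omega\frac{\det(I-sDg^TDg)}{J(sDg)}\,dx\le\int_\Omega J(sDg)\,dx,$$
where the last step uses $s\ge s^2$. Let $s\to1$. ∎

**Proof of Theorem 1 and of the inequality in Theorem 2.** Let $f$ be a maximizer, and let $D$ be a Euclidean ball with $\overline D\subset\Omega$. Mollify $f$ near $\overline D$ and multiply by $1-1/j$. This gives smooth maps $\varphi_j$ on $\partial D$, with Lipschitz constants less than one, that converge uniformly to $f|_{\partial D}$.

By Li's theorem, there are smooth spacelike solutions $f_j$ of (1.1) on $\overline D$ with boundary values $\varphi_j$. They are 1-Lipschitz, so a subsequence converges uniformly to some $\hat f\in\mathcal C(D,f|_{\partial D})$. By Proposition 3.2, $\hat f$ is weakly maximal. By (∗), it is the unique maximizer in that class.

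On the other hand, replacing $f$ on $D$ by any member of $\mathcal C(D,f|_{\partial D})$ gives a member of $\mathcal C(\Omega,\varphi)$. So $f|_{\overline D}$ is also a maximizer, and $f=\hat f$ on $D$. As $D$ was arbitrary, $f$ is weakly maximal.

Now (∗) gives parts 1 and 4 of Theorem 1, and the inequality in Theorem 2. Proposition 3.3 gives part 2 and the first assertion of part 3.

Finally, suppose $\varphi$ is 1-Lipschitz. By (5.1), every $g\in\mathcal C$ is 1-Lipschitz on $\overline\Omega$. Let $Z'$ be the union of the convex hulls of the null subsets of $\partial\Omega$. Lemma 3.1(a) gives $\Omega\cap Z'\subset Z$. Lemma 3.1(b) shows that $Z_k\subset Z'$ implies $Z_{k+1}\subset Z'$. Since $Z_0\subset Z'$, we conclude that $Z=\Omega\cap Z'$. ∎

Optimality in Theorem 2 is proved in Section 7.

**Proof of Corollary 3.** (1) By (∗) and the preceding proof, on each closed ball in its domain a weakly maximal map is a uniform limit of smooth spacelike solutions of (1.1). A diagonal sequence and Proposition 3.2 give the claim.

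(2) The listed maps are weakly maximal by definition. Conversely, let $f$ be weakly maximal on $\mathbb R^n$. If every point is regular, then $f$ is affine by [JX, Theorem 4.2]. That theorem states that a maximal spacelike $n$-submanifold of $\mathbb R^{n,m}$ that is closed in the Euclidean topology is a plane.

Otherwise, choose $x$ with $\dim L_x$ positive and as small as possible, and a unit vector $e\in L_x$. The proof of (3.2) is local. It shows that the maximal light segment through $x$ in direction $e$ has no endpoint. So $f(x+te)=f(x)+tv$ for all $t\in\mathbb R$, with $|v|=1$.

For each $y$, the function $t\mapsto q(F(y)-F(x)-t(e,v))$ is affine and nonnegative, hence constant. Thus $f(y)\cdot v-y\cdot e$ is constant. The 1-Lipschitz condition then shows that the component of $f$ in $v^\perp$ is a 1-Lipschitz function of the component of $y$ in $e^\perp$. This is the stated form, which is understood up to adding a constant multiple of $v$. ∎

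## 6. The Monge–Ampère equation

Warren's metric $dx\,dy$ on $\mathbb R^n\times\mathbb R^n$ has quadratic form $x\cdot y$. In the coordinates $\xi=(x+y)/2$, $\eta=(x-y)/2$, this becomes $|\xi|^2-|\eta|^2$. Gradient graphs of smooth convex solutions of $\det D^2u=c>0$ are spacelike and have zero mean curvature [JX, §4].

### 6.1. Warren's setting

Let $\Omega_0$ be a bounded domain with connected $C^1$ boundary. Let $u\in C^2(\Omega_0)\cap C^1(\overline\Omega_0)$ satisfy $D^2u>0$ and $\det D^2u=c$, and let $\Gamma$ be its gradient graph over $\overline\Omega_0$. Assume that $\nabla u$ is monotone on $\overline\Omega_0$, as it is when $u$ is globally convex. Then $\xi$ is injective on $\Gamma$.

If $u$ is only locally convex but lies in $C^2(\overline\Omega_0)$, then $\nabla u$ is Lipschitz. In that case the same injectivity holds after the isometry $(x,y)\mapsto(\lambda x,y/\lambda)$ with $\lambda$ large.

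By invariance of domain, $\Gamma$ is the graph $\eta=f(\xi)$ over the closure of a bounded domain $\Omega$ with $\partial\Omega=\xi(\partial\Gamma)$. Every point of $\Omega$ is regular, so $f$ is the maximizer of Theorem 1.

Let $\Sigma$ be one of Warren's competitors: compact, $C^1$, oriented, spacelike and homologous to $\Gamma$, with the same boundary. We check that it is the graph of a member of $\mathcal C$.

The projection $\xi$ is a local diffeomorphism on the interior of $\Sigma$. So $\Sigma$ has no closed components, and it is connected because its boundary is. All local degrees of $\xi|_\Sigma$ therefore have the same sign. Off $\partial\Omega$, the total degree equals that of $\xi|_\Gamma$. Hence points of $\Omega$ have exactly one preimage, and points outside $\overline\Omega$ have none. No interior point of $\Sigma$ projects to $\partial\Omega$: the projection is open, and by the Jordan–Brouwer theorem $\partial\Omega$ also bounds the exterior. Thus $\Sigma$ is the graph of some $g\in\mathcal C$.

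Theorem 2 now strengthens the conclusion of [W, Theorem 1.1] to
$$\operatorname{Vol}(\Gamma)-\operatorname{Vol}(\Sigma)\ge c_n\Psi(\tau). \tag{6.1}$$
This holds for every weakly spacelike Lipschitz graph $\Sigma$ over $\overline\Omega$ with the same boundary, and simple connectivity is not needed.

When $\nabla u$ is monotone, the boundary data are 1-Lipschitz. By (5.1), inequality (4.1) then holds for all $x,y\in\overline\Omega$ and $b\in[x,y]\cap\overline\Omega$. So the restriction on segments in the definition of $\tau$ can be dropped, and
$$\tau^2=\max\{-(x-x')\cdot(y-y'):\ (x,y)\in\Gamma,\ (x',y')\in\Sigma\}.$$

### 6.2. Alexandrov solutions

Let $u$ be a convex Alexandrov solution of $\det D^2u=c$ on a convex open set. It need not be differentiable or strictly convex. By monotonicity, the graph of $\partial u$ is the graph $\eta=f(\xi)$ of a 1-Lipschitz map. We claim that the domain of $f$ is open and that $f$ is weakly maximal.

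Fix $y_0\in\partial u(x_0)$ and a small closed ball $\overline D$ centred at $x_0$. On a ball, the Dirichlet problem for $\det D^2u=c$ with smooth data has a smooth convex solution [CNS]. By the comparison principle, $u$ is therefore a uniform limit on $\overline D$ of smooth convex solutions $u_j$.

Let $x(\xi)$ minimize $u(x)+|x|^2/2-2\xi\cdot x$ on $\overline D$, and define $x_j(\xi)$ in the same way. By strong convexity, $x(\xi)$ is continuous and $x_j\to x$ uniformly. At $\xi_0=(x_0+y_0)/2$ we have $x(\xi_0)=x_0$. So for $\xi$ near $\xi_0$ and large $j$, all these minimizers are interior. There, $f(\xi)=x(\xi)-\xi$ is the uniform limit of the regular maps $x_j(\xi)-\xi$. Proposition 3.2 proves the claim.

Consequently, over every open set compactly contained in the domain of $f$, the graph of $\partial u$ is the unique maximizer and satisfies (6.1), with the same constant $c_n$.

## 7. Examples

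**Optimality of $\Psi$.** Let $\Omega=\{|x|<R\}$ and $\varphi=0$, so that $f=0$. Fix a unit vector $v\in\mathbb R^m$ and $0<t\le R/3$.

For $n\ge3$, take $g=(t-|x|)_+\,v$. Then $\tau(f,g)=t$, and the volume deficit is the volume of a Euclidean ball of radius $t$.

For $n=2$, take
$$g=t\min\Big\{1,\frac{\log(R/|x|)}{\log(R/t)}\Big\}v.$$
Then $\|Dg\|\le1$ and $\tau(f,g)=t$. The deficit is at most
$$\int_\Omega|Dg|^2=\frac{2\pi t^2}{\log(R/t)}\le C\Psi(t).$$
This completes the proof of Theorem 2.

**Failure of anti-peeling.** Let $m=n$, let $\Omega$ be a ball, and let $K$ be an inscribed $n$-simplex. Write $K=\bigcap_{k\ge1}K_k$, where each $K_k$ is a closed ball, and let $\Pi_k$ be the nearest point projection onto $K_k$. Each $\Pi_k$ is 1-Lipschitz, and it preserves the distance between two distinct points only if both lie in $K_k$.

Hence $\sum_k2^{-k}\Pi_k$ is 1-Lipschitz, equals the identity on $K$, and strictly contracts every pair of distinct points not contained in $K$. Let $\varphi$ be its restriction to $\partial\Omega$. By Theorem 1, the maximizer is the identity on $K$, and it is analytic and spacelike on $\Omega\setminus K$.

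The light segments joining boundary points are just the edges of $K$, whereas the singular set is the solid simplex $K\cap\Omega$. So the Bartnik–Simon description of the singular set fails in higher codimension, and the convex hulls in Theorem 1 are necessary.
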